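# Parity and realization of the Cochran–Harvey and Thurston norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedl and Kim proved that the jumps in the sequence of Cochran–Harvey invariants of a 3-manifold are even. We weaken the hypotheses of their theorem and prove a converse in every first Betti number $b\ge2$. After rescaling, every bounded nondecreasing sequence of integral norms is the Cochran–Harvey sequence of a closed 3-manifold, and any integral norm bounding it can be prescribed as the Thurston norm. Under a general position hypothesis, parity is the only obstruction at every sufficiently large scale. At small scales there is a further obstruction: the dual Thurston ball has universally bounded covering radius. In particular, the parity condition does not characterize Thurston norms.

## 1. Introduction

Let $M$ be a compact connected oriented 3-manifold with empty or toroidal boundary. Write $x$ for its Thurston norm and $\pi^{(n)}$ for the rational derived series of $\pi=\pi_1M$. Put $\Gamma_n=\pi/\pi^{(n+1)}$, and let $\mathbb K(\Gamma)$ denote the Ore field of fractions of $\mathbb Z\Gamma$.

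For primitive $\phi\in H^1(M;\mathbb Z)$, let $\Gamma_n'=\ker(\phi:\Gamma_n\to\mathbb Z)$. The $n$-th localized Alexander module is $H_1(M;\mathbb K(\Gamma_n')[s^{\pm1}])$, with coefficients in a skew Laurent ring. Following Harvey [H1], let $r_n$ be its rank, which is independent of $\phi$. Let $\delta_n(\phi)$ be the $\mathbb K(\Gamma'_n)$-dimension of its torsion submodule. The invariant used in [FK] is $\delta_n$ when $r_n=0$, and $-\infty$ otherwise. Put
$$d_n(\phi)=\begin{cases}\delta_n(\phi)-1-b_3(M)&\text{if $\Gamma_n$ is cyclic,}\\ \delta_n(\phi)&\text{otherwise.}\end{cases}$$
We extend both functions homogeneously.

### Previous results

*Inequalities.* If $r_0=0$, then every $r_n=0$ and $d_0\le d_1\le\dots\le x$ (Cochran [Co], Harvey [H1, H2]). If also $b_1(M)\ge2$, each $\delta_n$ is a seminorm (Friedl–Harvey [FH]).

*Parity.* Friedl and Kim [FK] proved that if $r_0=0$, then all differences $d_{n+1}(\phi)-d_n(\phi)$ are even. For closed manifolds and link exteriors in $S^3$ with $r_0=0$, they also proved $\max(0,d_n)\equiv x\pmod2$. Friedl, Kim and Kitayama [FKK] later proved parity results for twisted Alexander polynomials over commutative fields.

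*Realization.* For knots, [FK] combines parity with Cochran's constructions to classify the numerical sequences that occur. For $b_1\ge2$, Harvey [H1, §11] constructed sequences with arbitrarily long strictly increasing initial segments. I know of no result realizing an arbitrary prescribed sequence of norms, even up to scale.

Realization has also been a long-standing problem for the Thurston norm alone. Its dual ball is a symmetric lattice polytope whose vertices are congruent modulo 2, and Thurston [Th] realized every such polygon. Sane [Sa] realized a family of higher-dimensional polytopes and recorded as open whether the parity condition suffices. Cigna [Ci] determined the nondegenerate norms arising from graph manifolds.

### New results

For a boundary torus $T$, let $\operatorname{div}(\phi|_T)$ be the divisibility of $\phi|_T$, with $\operatorname{div}(0)=0$.

**Theorem A.** *Suppose that $M$ is closed or that $r_n=0$. For every primitive $\phi$,*
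$$d_n(\phi)\equiv\sum_{T\subset\partial M}\operatorname{div}(\phi|_T)\pmod 2.$$
*If $\partial M$ is empty or incompressible, then also $d_n(\phi)\equiv x(\phi)\pmod 2$.*

This contains the main theorem of [FK]. It needs no rank hypothesis for closed manifolds, and only $r_n=0$ for manifolds with boundary.

Our main result is a converse. Fix $b\ge2$. A *chain* is a sequence
$$y=(y_0\le y_1\le y_2\le\dots\le y_\infty)$$
of norms on $\mathbb R^b$ that are integer-valued on $\mathbb Z^b$. Their dual balls $P_n$ are lattice polytopes [Th], so $y_0,y_1,\dots$ is eventually constant. We do not require $y_\infty$ to be its limit.

The chain is *realized* if there are a closed irreducible $M$ with $r_0=0$ and an isomorphism $H^1(M;\mathbb Z)\cong\mathbb Z^b$ such that
$$\delta_n=y_n\quad\text{for all finite }n,\qquad x=y_\infty .$$

Call the chain *tame* if:

- any two distinct polytopes $P_n$ have disjoint boundaries;
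- no facet of any $P_n$ meets two opposite facets of that polytope.

For $b=2$, the second condition excludes only parallelograms. In any dimension, it holds for all symmetric polytopes close enough to a given symmetric strictly convex body, since their facets are small.

**Theorem B.** *Let $y$ be a chain.*

1. *There is an integer $k_0>0$ such that $ky$ is realized for every positive multiple $k$ of $k_0$.*
2. *If $y$ is tame, then for every sufficiently large integer $k$, the chain $ky$ is realized if and only if all its norms are even-valued on $\mathbb Z^b$.*

In particular, every rational polyhedral norm is a Thurston norm up to scale. Some rescaling is necessary, even for the Thurston norm alone.

**Theorem C.** *There is an absolute constant $C$ with the following property. Suppose that $x$ is a norm, with dual ball $P\subset H_1(M;\mathbb R)$. Then the translates of $CP$ by integral homology classes cover $H_1(M;\mathbb R)$.*

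*Consequently, $k\|\cdot\|_\infty$ on $\mathbb Z^b$ can be a Thurston norm only if $k\ge b/(2C)$. For $b>4C$, the polytope $\operatorname{conv}(\pm2e_1,\dots,\pm2e_b)$ satisfies the parity condition but is not a dual Thurston ball.*

We do not determine the optimal $k_0$ or $C$, or whether tameness is necessary in B(2).

The proof of Theorem A adapts Milnor's duality for infinite cyclic covers [Mi]. Theorem B uses two established ideas: modifying a manifold deep in the derived series [Co, H1], and certifying the Thurston norm by twisted homology products [FK2]. We combine them with a flow and cut argument. Theorem C uses Gromov–Thurston straightening and Federer–Fleming averaging; related norm comparisons appear in [BD].

## 2. Parity

Let $\mathbb K$ be a skew field with involution. A homomorphism $\rho:\pi\to\mathbb K^\times$ is *unitary* if $\overline{\rho(g)}=\rho(g)^{-1}$. Poincaré duality and universal coefficients then apply to $\mathbb K$ as a local system.

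For $\phi\ne0$, let $M_\phi$ be the associated $\mathbb Z$-cover, which is disconnected if $\phi$ is not primitive. The groups $H_j(M_\phi;\mathbb K)$ are finitely generated over the principal ideal domain $\mathbb K[t^{\pm1}]$, where $t$ is central. Define
$$d_\rho(\phi)=\sum_j(-1)^{j+1}\dim_{\mathbb K}\operatorname{Tors}H_j(M_\phi;\mathbb K).$$
Here $H_0$ is torsion and $H_3=0$. If $M$ is closed, duality gives $\dim\operatorname{Tors}H_2=\dim H_0$. Otherwise $M$ has a 2-dimensional spine, so $H_2$ is free.

Let $\rho_n:\pi\to\mathbb K(\Gamma_n)^\times$ be the natural map. For primitive $\phi$, the modules for $\rho_n$ are obtained from Harvey's by the base change $s\mapsto st$, where $s\in\Gamma_n$ satisfies $\phi(s)=1$. On underlying vector spaces this is extension of scalars from $\mathbb K(\Gamma_n')$ to $\mathbb K(\Gamma_n)$. Moreover, $\dim H_0$ is 1 if $\Gamma_n$ is cyclic and 0 otherwise. Thus $d_{\rho_n}=d_n$.

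We will use two further facts.

**(F1)** If $H_*(M_\phi;\mathbb K)$ is finite-dimensional, then $d_\rho(\phi)\le x(\phi)$ [Fr, Theorems 1.1 and 1.2].

**(F2)** The invariants $r_n$ and $\delta_n$ depend only on $\pi/\pi^{(n+2)}$. Indeed, the module defining them is a localization of $\pi^{(n+1)}/\pi^{(n+2)}$.

**Proposition 2.1.** *Let $\rho$ be unitary. If $M$ is closed or $H_*(M_\phi;\mathbb K)$ is finite-dimensional, then $d_\rho(\phi)\equiv\sum_T\operatorname{div}(\phi|_T)\pmod2$.*

*Proof.* We first reduce to the case where $\rho$ is nontrivial on $\ker(\phi|_T)$ for every boundary torus $T$.

If there is boundary, then $H_*(M;\mathbb K(t))=0$, so duality gives $H_*(\partial M;\mathbb K(t))=0$. Hence $\rho$ is nontrivial on every torus where $\phi$ vanishes. If $\phi|_T\ne0$ and $\rho$ kills $\ker(\phi|_T)$, fill $T$ along that slope. The relative homology of the filled cover has dimension $\operatorname{div}(\phi|_T)$ and is concentrated in degree 2. Both sides of the congruence therefore decrease by that number. This completes the reduction.

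Choose a dual surface $S$ meeting each $T$ in $\operatorname{div}(\phi|_T)$ essential circles. These circles, and the components of $\partial M$ cut along them, are $\mathbb K$-acyclic. Thus $V=H_1(S;\mathbb K)$ has a nonsingular intersection form, and $\dim H_0(S)=\dim H_2(S)$. It follows that
$$\dim V\equiv\chi(S)\equiv\sum_T\operatorname{div}(\phi|_T)\pmod 2.$$
Put $H=H_1(M_\phi;\mathbb K)$ and $\mathcal T=\operatorname{Tors}H$. If boundary remains, then $H_0(M_\phi;\mathbb K)=0$. So in either case $d_\rho(\phi)\equiv\dim\mathcal T$. It remains to prove $\dim\mathcal T\equiv\dim V$.

The lifts $S_j$ of $S$ divide $M_\phi$ into halves $M_{\ge j}$ and $M_{\le j}$. Let $I_j$ be the image of $H_1(M_{\ge j})$ in $H$. Then $I_0$ is finitely generated over $\mathbb K[t]$, $I_j=t^jI_0$, and $\bigcup_jI_j=H$. The finite-dimensional invariant subspace $\mathcal T$ lies in one $I_j$, hence in all. In the free module $H/\mathcal T$, the exponents occurring in the image of $I_0$ are bounded below. Therefore $\mathcal T=\bigcap_jI_j$. The same description holds for the negative halves.

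Identify $S$ with $S_0$, and let $\iota:V\to H$ be induced by inclusion. Let $A_+$ and $A_-$ be the kernels of the maps from $V$ to $H_1(M_{\ge0})$ and $H_1(M_{\le0})$. Mayer–Vietoris gives
$$\mathcal T\subset\iota(V),\qquad\ker\iota=A_++A_-.$$

By duality, the kernel of $V\oplus H_1(S_j)\to H_1(M_{[0,j]})$ is its own orthogonal complement. For large $j$, its intersection with $V$ is $A_+$. Hence $A_+\subset A_+^\perp$, and $A_+^\perp$ consists of the classes homologous in $M_{[0,j]}$ to a class on $S_j$.

If $\iota(a)\in I_j$, Mayer–Vietoris gives $a_-\in A_-$ such that $a-a_-$ vanishes in $H_1(M_{\ge0},M_{\ge j})=H_1(M_{[0,j]},S_j)$. Thus $\iota^{-1}(I_j)=A_+^\perp+A_-$ for large $j$. Using both ends, we obtain
$$\iota^{-1}(\mathcal T)=A_+^\perp+A_-=A_-^\perp+A_+.$$
Taking orthogonal complements shows that $A_+^\perp\cap A_-\subset A_+$. Consequently $\mathcal T\cong A_+^\perp/A_+$, and
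$$\dim\mathcal T=\dim V-2\dim A_+.\qquad\square$$

*Proof of Theorem A.* Apply the proposition to $\rho_n$. For the second assertion, take a norm-minimizing surface and cap off its inessential boundary circles. If $\partial M$ is incompressible, the resulting surface $S$ has no disc components. Then $x(\phi)\equiv\chi(S)\equiv b_0(\partial S)\equiv\sum_T\operatorname{div}(\phi|_T)\pmod2$. $\square$

## 3. A weighted square complex

Fix a chain $y$, and choose $N$ such that $y_n=y_N$ for all finite $n\ge N$. In Sections 3 and 4, the index $n$ ranges over $\{0,\dots,N,\infty\}$.

Put $\Lambda=\operatorname{Hom}(\mathbb Z^b,\mathbb Z)$, so that $P_n\subset\Lambda_{\mathbb R}$. Choose nonzero $\phi_1,\dots,\phi_m\in\mathbb Z^b$, distinct up to sign, that include a normal to every facet of every $P_n$. They embed $\Lambda$ in $\mathbb Z^m$. Fix an integer $\ell>\max_i y_\infty(\phi_i)$ and put
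$$\widetilde\Omega=\Lambda_{\mathbb R}+(-\ell,\ell)^m,\qquad\Omega=\widetilde\Omega/\Lambda.$$

The hyperplanes $z_i\in\frac12+\mathbb Z$ cut the open convex set $\widetilde\Omega$ into bounded convex cells. There are finitely many modulo $\Lambda$. Let $X$ be the dual 2-complex in $\Omega$. Its vertices, edges and squares correspond to cells of codimension 0, 1 and 2. By general position, $\pi_1X=\Lambda$.

An edge has *type $i$* if it crosses a hyperplane on which $z_i$ is constant. Orient it towards increasing $z_i$. The cocycle counting edges of type $i$ represents $\phi_i$.

Let $w(e)$ be the $(m-1)$-volume of the cell dual to $e$, divided by $\operatorname{vol}\Omega$. This is a positive rational number. The level sets of $z_i:\Omega\to\mathbb R/\mathbb Z$ are translates of one another, so Fubini's theorem gives
$$\sum_{e\text{ of type }i}w(e)=1.\tag{1}$$
Every $v\in\Lambda_{\mathbb R}$ defines a constant vector field tangent to $\partial\widetilde\Omega$. By the divergence theorem,
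$$\sum_i\ \sum_{e\text{ of type }i}w(e)\phi_i(v)\,e\quad\text{is a 1-cycle of }X.\tag{2}$$

Now fix a vertex $v$ of $P_n$. Call $i$, and every edge of type $i$, *tight* if $\epsilon_i\phi_i(v)=y_n(\phi_i)$ for a sign $\epsilon_i$. Reorient the tight edges by these signs, and put
$$\phi_v=\sum_{i\text{ tight}}\epsilon_i\phi_i.$$
The summands include outer normals to all facets at $v$. They therefore span $\mathbb R^b$, and $v$ is the unique maximizer of $\phi_v$ on $P_n$. Every edge is tight for some vertex of $P_n$.

A *block* is a component of the complex obtained by deleting the tight edges and all squares containing them. For a set $U$ of vertices in a block, define:

- $\operatorname{in}U$, the tight edges whose head lies in $U$;
- $\operatorname{out}U$, the tight edges whose tail lies in $U$;
- $\operatorname{cut}U$, the non-tight edges with exactly one end in $U$.

Each block lifts isomorphically to the dual 2-complex of a region $O$ of $\widetilde\Omega$ cut out by the tight hyperplanes. The region $O$ is convex and bounded. In particular, **blocks are simply connected**.

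Every line in direction $v$ that meets $O$ enters it at a unique point, and this point lies in $\widetilde\Omega$. The entrance set is a union of cells, homeomorphic to the open convex set $O/\mathbb Rv$. Its top-dimensional cells are dual to the incoming edges. Removing its cells of dimension at most $m-3$ leaves it connected. Thus **the incoming $(m-1)$-cells of $O$ are connected to one another through $(m-2)$-cells**. The same holds for the outgoing cells.

Let $|X|$ be the number of cells of $X$, and put $L=16|X|$.

**Lemma 3.1.** *Let $D$ be a common denominator of the $w(e)$. Suppose that $k$ is sufficiently large, and that either $D\mid k$ or $y$ is tame. Then there are even integers $c_n(e)$ such that:*

(a) $L<c_0(e)\le\dots\le c_N(e)\le c_\infty(e)$;

(b) $\sum_{e\text{ of type }i}c_n(e)=2k\,y_n(\phi_i)$;

(c) *if $U$ is the full vertex set of a block for a vertex of $P_n$, then $c_n(\operatorname{in}U)=c_n(\operatorname{out}U)$;*

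(d) *if $U$ is a nonempty proper subset of such a vertex set, then*
$$c_n(\operatorname{in}U)+c_n(\operatorname{cut}U)>c_n(\operatorname{out}U)+L.$$

*Proof.* For $e$ of type $i$, put $w_n(e)=w(e)y_n(\phi_i)$. By (2), $w_n$ satisfies the equations in (c).

On a non-tight edge, $w_n(e)>|w(e)\phi_i(v)|$. Since blocks are connected, (2) also gives
$$w_n(\operatorname{in}U)+w_n(\operatorname{cut}U)>w_n(\operatorname{out}U)$$
for every $U$ as in (d). If $D\mid k$, we can therefore take $c_n=2kw_n$.

Suppose now that $y$ is tame. We will construct integers $a_n(e)$, depending only on $P_n$, that satisfy the equations in (c) and sum to $y_n(\phi_i)$ over the edges of type $i$. Given these, let $k'\in[0,D)$ be the residue of $k$ modulo $D$, and set
$$c_n=2(k-k')w_n+2k'a_n.$$
This satisfies (b) and (c), and $c_n=2kw_n+O(1)$. Distinct norms in a tame chain differ strictly at every $\phi_i$. Hence (a) and (d) hold for large $k$.

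To construct $a_n$, order $\Psi=\{\pm\phi_i\}$ lexicographically. Negation reverses this order. Write $\psi\sim\psi'$ if $\psi$ and $\psi'$ attain their maxima on $P_n$ at a common point. By tameness, we never have both $\psi\sim\psi'$ and $\psi\sim-\psi'$.

Consider the box $\prod_j[0,y_n(\phi_j)]\subset\widetilde\Omega$. Say that $\phi_j$ *starts* at $0$ and *ends* at $y_n(\phi_j)$, and reverse these values for $-\phi_j$. For $\psi=\pm\phi_i$, let $\sigma_\psi$ be the edge of the box in direction $i$ whose $j$-th coordinate, for $j\ne i$, is:

- the end of $\psi'$, if $\psi'\in\{\pm\phi_j\}$ satisfies $\psi'\sim\psi$ and $\psi'<\psi$;
- the start of $\psi'$, if $\psi'\in\{\pm\phi_j\}$ satisfies $\psi'\sim\psi$ and $\psi'>\psi$;
- zero, if neither sign of $\phi_j$ is related to $\psi$.

Then $\sigma_{-\psi}=\sigma_\psi$. Each unit segment of $\sigma_{\phi_i}$ determines an edge of $X$ of type $i$. Let $a_n(e)$ be the number of segments that determine $e$. These numbers have the required sums.

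Fix a vertex $v$, and list the tight classes $\epsilon_i\phi_i$ as $\psi_1<\dots<\psi_p$. They are pairwise related. Traverse each $\sigma_{\psi_j}$ from start to end. The last point of $\sigma_{\psi_j}$ and the first point of $\sigma_{\psi_{j+1}}$ have the same tight coordinates, so they lie in the same lifted block.

The total displacement in a tight coordinate $i$ is $\epsilon_iy_n(\phi_i)=\phi_i(v)$. Since $v\in\Lambda$, we obtain a closed directed walk through the blocks of $X$. It uses each tight edge $e$ exactly $a_n(e)$ times, which proves (c) for $a_n$. $\square$

Fix $k$ and $c_n$ as in the lemma. We will realize the chain $2ky$.

## 4. Models and surgery

### Models

A *model* is a closed oriented 3-manifold $M$ with the following decomposition.

- Each vertex $u$ of $X$ has a compact connected 3-dimensional *piece* $W_u$.
- The pieces are glued along disjoint connected surfaces $R_e$, called *walls*, as prescribed by the edges of $X$.
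- The remainder consists of solid tori $D^2\times S^1$, two for each square. The walls meet each of these in four circles $\{p\}\times S^1$, and $\partial D^2$ crosses the walls according to the boundary of the square.

To construct a model, take a punctured 3-sphere for each vertex and glue along 2-spheres according to the edges. For each square, choose two knots following its boundary, all disjoint, and perform integral surgery on them.

The resulting walls are planar. Each has an even number of boundary circles, and this number is less than $L$. Adding a trivial handle to a wall inside a small ball changes the decomposition but not $M$, and increases $-\chi(R_e)$ by 2. We call this *stabilization*. By stabilizing, we arrange $-\chi(R_e)=c_0(e)$.

Collapsing the decomposition gives a map $M\to X$ and an isomorphism
$$H_1(M;\mathbb Z)\Big/\sum_u\operatorname{im}H_1(W_u;\mathbb Z)\cong H_1(X;\mathbb Z)=\Lambda.\tag{3}$$
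If a knot in a piece has infinite order in $H_1(M)$, integral surgery on it lowers $b_1(M)$. We may therefore assume that **all models satisfy $b_1(M)=b$**. Then $H^1(M;\mathbb Z)=\mathbb Z^b$, and every loop in a piece is torsion in $H_1(M)$.

Extend the walls radially to the cores of the solid tori. The extended walls of type $i$ form a closed embedded surface $F_i$ dual to $\phi_i$. If $-\chi(R_e)=c_n(e)$ for all $e$, then $F_i$ has no sphere components, so $x(\phi_i)\le2ky_n(\phi_i)$. The vertices of the unit ball of $y_n$ are among the points $\pm\phi_i/y_n(\phi_i)$. Therefore
$$x\le2k\,y_n.\tag{4}$$

For a vertex $v$ of $P_n$, cut $M$ along the tight $F_i$. The components $Z$ correspond to the blocks of $X$, and we also call them blocks. Write $\partial Z=\partial_-Z\cup\partial_+Z$, where $\partial_-Z$ consists of the incoming extended walls and $\partial_+Z$ of the outgoing ones.

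The two observations preceding Lemma 3.1, together with the analogue of (3) for $Z$, give:

**(G)** The surfaces $\partial_\pm Z$ are nonempty and connected, and $H_1(Z;\mathbb Z)$ is generated by loops in pieces.

### Moves

Put $\pi^{(\infty)}=\bigcap_j\pi^{(j)}$, and let $\rho$ be unitary. Let $J$ be a knot in the interior of a piece such that:

- $\rho(J)=1$;
- $J$ bounds a connected oriented embedded surface $\Sigma\subset M$ whose loops lie in $\pi^{(n)}$.

An *$n$-move* is surgery on $J$ with slope $\mu+q\lambda$, where $q\in\mathbb Z$, $\mu$ is the meridian, and $\lambda$ is the longitude determined by $\Sigma$. Since $\rho$ kills $\mu$ and $\lambda$, it extends from the knot exterior to the new manifold.

**Lemma 4.1.** *An $n$-move preserves $\pi/\pi^{(j)}$, as a quotient of the knot exterior group, for every finite $j\le n+1$.*

*Proof.* Let $\hat\pi$ be the new fundamental group. Let $\bar\pi$ be the common quotient of $\pi$ and $\hat\pi$ obtained by killing $\mu$ and $\lambda$. The longitude is a product of commutators of loops on $\Sigma$. Hence $\pi/\pi^{(j)}=\bar\pi/\bar\pi^{(j)}$ for $j\le n+1$.

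It suffices to prove that $\mu,\lambda\in\hat\pi^{(j)}$ for these $j$. This holds for $j=0$. If it holds for some $j\le n$, then $\hat\pi/\hat\pi^{(j)}=\pi/\pi^{(j)}$, so the loops on $\Sigma$ lie in $\hat\pi^{(j)}$. Thus $\lambda$ and $\mu=\lambda^{-q}$ lie in $\hat\pi^{(j+1)}$. $\square$

For the rest of this section, (co)homology has coefficients in $\mathbb K$. A *triple* $(Q,A,B)$ is a compact oriented 3-manifold $Q$ whose boundary is divided along circles into subsurfaces $A$ and $B$. Note that
$$\chi(Q,B)=\tfrac12\bigl(\chi(A)-\chi(B)\bigr).\tag{5}$$

**Lemma 4.2.** *Let $(Q,A,B)$ be a triple with unitary coefficients that are trivial on a framed knot $J\subset Q$. Let $Q_q$ be the result of surgery with slope $\mu+q\lambda$. For all but finitely many $q$, and provided $\operatorname{char}\mathbb K=0$,*
$$\dim H^1(Q_q,A)\le\dim H^1(Q,A).$$
*The inequality is strict if both $H^1(Q,A)$ and $H^1(Q,B)$ contain classes that are nonzero on $J$.*

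*Proof.* Let $E$ be the knot exterior. Then
$$H^1(Q_q,A)=\{z\in H^1(E,A):z(\mu)+qz(\lambda)=0\}.$$
If evaluation on $\mu$ is nonzero, this subspace has codimension one for $q=0$ and for all but at most one other $q$. If evaluation on $\mu$ is zero, then $H^1(Q,A)=H^1(E,A)$. In both cases the inequality follows.

Suppose that $z'\in H^1(Q,B)$ is nonzero on $J$, and let $z\in H^1(E,A)$. The peripheral torus is null-homologous in $(E,\partial Q)$. Evaluating $\overline{z'}\smile z$ on it gives
$$\overline{z'(\mu)}\,z(\lambda)-\overline{z'(\lambda)}\,z(\mu)=0.$$
Since $z'(\mu)=0$ and $z'(\lambda)\ne0$, we get $z(\mu)=0$ for every $z$. If also $z(\lambda)\ne0$ for some $z$, the dimension drops for every $q\ne0$. $\square$

### Making every block a homology product

**Proposition 4.3.** *Let $M$ be a model with $-\chi(R_e)=c_n(e)$. Let $\rho$ be unitary with virtually solvable image, and let $\operatorname{char}\mathbb K=0$. Assume that:*

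- *if $n=0$, then $\rho=\rho_0$;*
- *if $n>0$, then $\rho$ is nontrivial on every wall, and every piece contains a loop in $\pi^{(n)}\setminus\ker\rho$.*

*After finitely many $n$-moves, $H_*(Z,\partial_\pm Z)=0$ for every vertex $v$ of $P_n$ and every corresponding block $Z$.*

*Proof.* By Lemma 4.1 and general position, $n$-moves preserve the hypotheses.

We use a finite list of triples. For each $v$ and each block $Z$, include $(Z,\partial_-Z,\partial_+Z)$. For each nonempty proper set $U$ of vertices in that block, also include $(Q_U,A_U,B_U)$, defined as follows:

- $Q_U$ consists of the pieces indexed by $U$, glued along the non-tight walls with both ends in $U$;
- $A_U\subset\partial Q_U$ is the disjoint union of the incoming walls and the cut walls;
- $B_U$ is the rest of the boundary, a union of outgoing walls and annuli.

Among all models obtainable by $n$-moves, choose one minimizing the sum of $\dim H^1(Q,A)$ over this list.

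**Step 1.** *For every listed triple and every piece $W_u\subset Q$, at least one of the restrictions*
$$H^1(Q,A)\to H^1(W_u),\qquad H^1(Q,B)\to H^1(W_u)$$
*is zero.*

Suppose instead that $z\in H^1(Q,A)$ and $z'\in H^1(Q,B)$ both have nonzero restriction.

Let $G=\rho(\pi_1W_u)$. We claim that $H^1(G;\mathbb K)=0$. For finite $G$, this follows from characteristic zero. Otherwise $G$ has a nontrivial abelian normal subgroup $G_0$. For $1\ne g\in G_0$, the element $g-1$ acts on $H^*(G_0;\mathbb K)$ both invertibly and as zero. This cohomology therefore vanishes, and inflation–restriction proves the claim.

By inflation–restriction again, $z$ and $z'$ restrict to nonzero homomorphisms on $\ker(\rho|_{\pi_1W_u})$. A group is not the union of two proper subgroups, so some $\alpha$ in this kernel satisfies $z(\alpha)\ne0$ and $z'(\alpha)\ne0$.

If $n=0$, choose a knot $J\subset W_u$ representing a positive power of $\alpha$ that is null-homologous in $M$. It supports a $0$-move, and both classes are nonzero on it.

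If $n>0$, choose $\eta\in\pi_1W_u$ mapping into $\pi^{(n)}\setminus\ker\rho$. Embed a wedge of circles in $W_u$ representing $\eta$ and $[\eta,\alpha]$, and thicken it to a once-punctured torus. Its loops lie in $\pi^{(n)}$. Its boundary $J$ represents $[\eta,[\eta,\alpha]]\in\ker\rho$, so $J$ supports an $n$-move. The cocycle identity gives
$$z(J)=(\rho(\eta)-1)^2z(\alpha)\ne0,$$
and likewise for $z'$.

In either case, Lemma 4.2 provides a move that decreases one term of our sum and increases none. This contradicts minimality.

**Step 2.** *For every block $Z$, one of the groups $H^1(Z,\partial_\pm Z)$ restricts to zero on all its pieces.*

Let $U$ be the set of $u$ for which $H^1(Z,\partial_-Z)\to H^1(W_u)$ is nonzero. If $U$ is empty, we are done. If $U$ contains every vertex of the block, we are done by Step 1. Suppose that neither holds.

A class in $H^1(Z,\partial_-Z)$ vanishes on the incoming walls. It also vanishes on the cut walls, since each of these lies in a piece outside $U$. Its restriction to $Q_U$ therefore lifts to $H^1(Q_U,A_U)$. Thus $H^1(Q_U,A_U)\to H^1(W_u)$ is nonzero for every $u\in U$.

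By Step 1, $H^1(Q_U,B_U)$ restricts to zero on every piece. The sequence of the pair and Mayer–Vietoris now give
$$\dim H^1(Q_U,B_U)\le b_0(B_U)+\#\{\text{edges of }X\}.$$
The surface $B_U$ is assembled from at most one wall per edge and eight annuli per square. Also $\dim H^3(Q_U,B_U)\le|U|$. Hence
$$\chi(Q_U,B_U)\ge-8|X|=-L/2.$$
But (5) and Lemma 3.1(d) give
$$2\chi(Q_U,B_U)=c_n(\operatorname{out}U)-c_n(\operatorname{in}U)-c_n(\operatorname{cut}U)<-L,$$
a contradiction.

**Step 3.** *For either sign, $H^1(Z,\partial_\pm Z)\to\bigoplus_uH^1(W_u)$ is injective.*

If $n=0$, then (G) shows that $\rho_0$ is trivial on $Z$. Injectivity now follows directly from (G).

If $n>0$, then $H^0(R_e)=0$ for every wall, and so $H^0(\partial_\pm Z)=0$. Let $Z^\circ\subset Z$ be the union of the pieces. Up to homotopy, $Z$ is obtained from $Z^\circ$ by attaching cells of dimension at least two. Each map in
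$$H^1(Z,\partial_\pm Z)\to H^1(Z)\to H^1(Z^\circ)\to\bigoplus_uH^1(W_u)$$
is therefore injective, the last by Mayer–Vietoris.

**Conclusion.** Steps 2 and 3 give $H^1(Z,\partial_\pm Z)=0$ for one sign. The relative groups in degrees 0 and 3 vanish, because $Z$ is connected and both boundary parts are nonempty. The relative Euler characteristic is zero by (5) and Lemma 3.1(c). So the relative cohomology vanishes for that sign. Duality and universal coefficients give the assertion for both signs. $\square$

**Corollary 4.4.** *For the model produced by Proposition 4.3:*

1. *For every vertex $v$ of $P_n$, $H_*(M_{\phi_v})$ is finite-dimensional and $d_\rho(\phi_v)=2k\,y_n(\phi_v)$.*
2. *If $n$ is finite and $\rho=\rho_n$, every wall contains a loop in $\pi^{(n+1)}\setminus\pi^{(n+2)}$.*

*Proof.* The cover $M_{\phi_v}$ has one copy of each block at each integer height. Crossing a tight wall positively raises the height by one. Let $S$ be the union of the extended walls between heights $-1$ and $0$.

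Around a circle where two tight surfaces cross, the four sectors have heights $h,h+1,h+2,h+1$. It follows that $S$ is a closed surface containing one copy of each tight wall. It also follows that $M_{\phi_v}$ is built from $S$ by attaching the blocks of heights $0,1,\dots$ along $\partial_-Z$, and those of heights $-1,-2,\dots$ along $\partial_+Z$.

By excision, $H_*(S)\to H_*(M_{\phi_v})$ is an isomorphism. Hence
$$d_\rho(\phi_v)=-\chi(S)=2k\sum_{i\text{ tight}}y_n(\phi_i)=2k\,y_n(\phi_v).$$

For (2), choose $v$ for which $e$ is tight. We have
$$\dim H^1(R_e)\ge c_n(e)>L>\dim H^1(\partial R_e).$$
Some nonzero class on $R_e$ therefore vanishes on its boundary. It extends to $S$, and then to a class $z\in H^1(M_{\phi_v})$.

As in Step 1, $z$ is nonzero on some loop $\eta\subset R_e$ in $\ker\rho_n=\pi^{(n+1)}$. The restriction of $z$ to $\pi^{(n+1)}$ is a homomorphism to the torsion-free abelian group $(\mathbb K,+)$, so it kills $\pi^{(n+2)}$. Thus $\eta\notin\pi^{(n+2)}$. $\square$

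## 5. Proof of Theorem B

We use the following observation.

**(S)** If a seminorm $f\le2ky_n$ agrees with $2ky_n$ at $\phi_v$ for every vertex $v$ of $P_n$, then $f=2ky_n$.

Indeed, a supporting functional of $f$ at $\phi_v$ lies in $2kP_n$ and maximizes $\phi_v$ there. It must equal $2kv$. So the dual ball of $f$ contains every vertex of $2kP_n$.

**Stage 0.** Apply Proposition 4.3 with $\rho_0$. Corollary 4.4 gives $r_0=0$. Together with (4), the inequality $\delta_0\le x$, and (S), it gives $\delta_0=x=2ky_0$.

**Stages $1\le n\le N$.** Stabilize the walls to complexities $c_n$, using Lemma 3.1(a). By Corollary 4.4(2) at the preceding stage, every wall contains a loop in $\pi^{(n)}\setminus\pi^{(n+1)}$. Hence so does every piece, and Proposition 4.3 applies with $\rho=\rho_n$.

By Lemma 4.1, the moves preserve $\pi/\pi^{(n+1)}$. The extended representation is therefore still $\rho_n$. By (F2), $r_0$ and $\delta_0,\dots,\delta_{n-1}$ are unchanged. As at stage 0, we obtain $\delta_n=x=2ky_n$.

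After stage $N$, monotonicity gives $\delta_j=2ky_N$ for every $j\ge N$. All the Cochran–Harvey norms now have their prescribed values.

**Stage $\infty$.** Stabilize to complexities $c_\infty$, and take a connected sum with a Poincaré homology sphere inside every piece. Its fundamental group is the perfect binary icosahedral group $I^*$, a subgroup of the unit quaternions. The new free factors lie in $\pi^{(\infty)}$, and no quotient $\pi/\pi^{(j)}$ changes.

Since $\Gamma_1$ is poly-(torsion-free abelian), its quaternionic group ring $\mathbb H[\Gamma_1]$ is an Ore domain. Let $\mathbb K$ be its field of fractions, with the involution induced by quaternion conjugation and group inversion. Define
$$\rho:\pi\longrightarrow\Gamma_1\times I^*\subset\mathbb K^\times$$
by the natural map to $\Gamma_1$ on the old fundamental group, and by the identity on each new copy of $I^*$.

This representation is unitary and has virtually solvable image. It is nontrivial on every wall, by stage 0 and Lemma 4.1. Every piece contains a loop in $\pi^{(\infty)}\setminus\ker\rho$.

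Apply Proposition 4.3 with $n=\infty$. By Lemma 4.1 and (F2), no $r_j$ or $\delta_j$ changes. Corollary 4.4(1), (F1), (4) and (S) give $x=2ky_\infty$.

Since $r_0=0$, Mayer–Vietoris shows that only one prime summand has positive first Betti number. The others are rational homology spheres, whose fundamental groups map trivially to every $\Gamma_j$. Discarding them changes none of our invariants. The remaining summand is irreducible because $b\ge2$.

We have realized $2ky$ for every $k$ allowed by Lemma 3.1. This proves B(1).

For B(2), necessity follows from Theorem A. If some $y_n$ takes an odd value, the parity condition forces the scale to be even, and we have realized every large even scale. Otherwise $y/2$ is a tame chain, and applying the construction to $y/2$ realizes $ky$ for every large $k$. $\square$

## 6. Proof of Theorem C

**Lemma 6.1.** *There is an absolute constant $C\ge1$ with the following property. For every oriented finite-volume hyperbolic 3-manifold $Y$, there are a finite connected graph $G$ and a $\pi_1$-surjective map $G\to Y$ such that the pullback of every $\phi\in H^1(Y;\mathbb Z)$ has a cocycle representative $z$ with*
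$$\sum_{e\subset G}|z(e)|\le C\,x(\phi).$$

*Proof.* By the Margulis lemma, there is a universal $\varepsilon>0$ such that the part of $Y$ with injectivity radius at least $\varepsilon$ is compact, connected and $\pi_1$-surjective. Put $r=\varepsilon/10$.

Take a maximal $r$-separated subset of this thick part as the vertex set of $G$. Join vertices at distance at most $3r$ by geodesic segments. Subdividing paths in the thick part into arcs of length at most $r$ shows that $G$ is connected and $\pi_1$-surjective.

To each edge associate the embedded convex ball of radius $4r$ about one of its endpoints. By volume packing, each point of $Y$ lies in the balls of at most $C_1$ edges, where $C_1$ is universal.

Let $S$ be a norm-minimizing surface dual to $\phi$. Components with $\chi\ge0$ are null-homologous, so discard them. Triangulate $S$ using one vertex on each closed component and one on each boundary circle. This takes at most $5x(\phi)$ triangles.

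Place $\partial S$ in horoball cusp neighbourhoods disjoint from all the chosen balls, and straighten the triangles. Horoballs are convex, so the result is a cycle relative to these neighbourhoods, still dual to $\phi$. Its total area is at most $5\pi x(\phi)$.

Now move each vertex of $G$ independently to a uniformly random point within distance $r$, and straighten the edges. This changes $G\to Y$ by a homotopy. Each edge stays in its associated ball and has length at most $5r$.

For a Borel subset $\Sigma$ of a plane in $\mathbb H^3$, consider the volume of the set of pairs $(p,q)$ such that $d(p,q)\le5r$ and $[p,q]$ crosses $\Sigma$ transversely. As a function of $\Sigma$, this is a locally finite isometry-invariant measure on the plane. It is therefore a universal multiple of area.

Consequently, the expected number of intersections of a perturbed edge with the straightened surface is at most a universal constant $C_2$ times the area in its ball, counted with multiplicity. Summing over edges, the expected total is at most $5\pi C_1C_2\,x(\phi)$.

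Choose a perturbation in general position whose total is at most this bound. Its signed intersection numbers define the required cocycle $z$. $\square$

*Proof of Theorem C.* For any 3-manifold $Y$ with empty or toroidal boundary, let $\Lambda_Y$ be the integral lattice in $H_1(Y;\mathbb R)$, and put
$$P_Y=\{a\in H_1(Y;\mathbb R):\phi(a)\le x(\phi)\text{ for all }\phi\}.$$
We prove the more general statement
$$\operatorname{span}P_Y\subset CP_Y+\Lambda_Y.\tag{6}$$

First let $Y$ be hyperbolic. Represent $a\in H_1(Y;\mathbb R)$ by a real cycle $f$ in the graph of Lemma 6.1. There is an integral cycle $f'$ with $|f(e)-f'(e)|\le1$ on every edge. To find it, observe that the edges with nonintegral values, if any, contain a circuit. Add a multiple of that circuit until some value first becomes integral, and repeat.

For every integral $\phi$, the lemma gives
$$|\phi(a-[f'])|=|\langle z,f-f'\rangle|\le C\,x(\phi).$$
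By homogeneity and continuity, $a-[f']\in CP_Y$. This proves (6) in the hyperbolic case.

If $Y$ is Seifert fibred, its norm vanishes on classes that vanish on a regular fibre. Thus $P_Y$ is a point or a symmetric segment with integral endpoints, and (6) is immediate.

In general, geometrization cuts $Y$ along spheres and incompressible tori into hyperbolic and Seifert pieces $Y_j$, with sphere boundaries capped off. The Thurston norm is additive under these decompositions:
$$x_Y(\phi)=\sum_jx_{Y_j}(\phi|_{Y_j})$$
(see [EN, Proposition 3.5] for tori). Hence $P_Y$ is the Minkowski sum of the images of the $P_{Y_j}$. Adding the inclusions (6) for the pieces proves (6) for $Y$.

When $x$ is a norm, $P_M$ spans $H_1(M;\mathbb R)$, and we obtain the covering assertion.

Finally, the dual ball of $k\|\cdot\|_\infty$ is the $\ell^1$-ball of radius $k$. The point $(\frac12,\dots,\frac12)$ has $\ell^1$-distance $b/2$ from $\mathbb Z^b$. The covering assertion therefore forces $Ck\ge b/2$. $\square$
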